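\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}^{+}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfI}{\mathbf{I}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\ddc}{dd^c}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\Capa}{\mathrm{Cap}}
\newcommand{\lct}{\mathrm{lct}}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\hvol}{\widehat{\mathrm{vol}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vphi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
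\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Moser--Trudinger inequalities and K-stability of Fano cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Moser's inequality at the critical exponent for the complex Monge--Amp\`ere energy on any bounded hyperconvex domain in $\bC^n$, with no symmetry assumption. This gives the sharp Moser--Trudinger inequality conjectured by Berman and Berndtsson. On a quasi-regular Fano cone, we show that the inequality holds with the exponent given by the normalized volume of the grading if and only if the base is K-semistable. A key step is to twist extremal functions by the torus action.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

All varieties are complex, and $n\ge 2$. Moser's theorem \cite{Mos71} says that a function $u$ on a bounded plane domain, with zero boundary values and Dirichlet integral at most $1$, satisfies a uniform bound on $\int e^{4\pi u^2}$. For plurisubharmonic (psh) functions on a domain of $\bC^n$, the Dirichlet integral is replaced by the Monge--Amp\`ere energy. The analogous inequality is known below the critical exponent, by \cite{ACKPZ, BB22}. Moser's proof of the critical case uses Schwarz symmetrization, which does not in general preserve plurisubharmonicity.

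This paper treats the critical case. We use the existence theorem from Chi Li's work \cite{Li22} on K\"ahler--Einstein metrics on singular Fano varieties with continuous automorphism groups.

\vskip 2mm
\noindent{\bf Notation:}
\begin{enumerate}[(i)]
\item $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\MA(u)=(\ddc u)^n$, so that $\MA(\log|z|^2)=\delta_0$. We write $a^+=\max(a,0)$. The unit disc is $\bD$ and the unit ball of $\bC^n$ is $\bB$.
\item Let $\Omega$ be a bounded open subset of a normal affine variety of dimension $n$. Then $\cT(\Omega)$ is the set of continuous functions on $\overline\Omega$ that are psh on $\Omega$ and vanish on $\partial\Omega$. For $u\in\cT(\Omega)$ we put
\[
\bfI(u)=\int_\Omega(-u)\,\MA(u),\qquad \mass(u)=\int_\Omega\MA(u),\qquad m_u(t)=\int_{\{u<-t\}}\MA(u).
\]
\item If $\Omega\subset\bC^n$ is bounded and hyperconvex, then $\cE_0(\Omega)$, $\cE^1(\Omega)$ and $\cF(\Omega)$ are Cegrell's classes \cite{Ceg98,Ceg04}. The energy $\bfI$ is defined on $\cE^1$ and the mass on $\cF$. The capacity $\Capa(K,\Omega)$ is the supremum of $\int_K\MA(v)$ over psh functions $v$ on $\Omega$ with $-1\le v\le 0$.
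\end{enumerate}

Our first result is the following.

\begin{thm}\label{thm-Cn}
There is a constant $C_n$ with the following property. Let $\Omega\subset \bC^n$ be a bounded hyperconvex domain and set $C=C_n\,\mathrm{diam}(\Omega)^{2n}$.
\begin{enumerate}[(1)]
\item If $u\in\cE^1(\Omega)$ and $\bfI(u)\le 1$, then $\displaystyle\int_\Omega \exp\big(n|u|^{\frac{n+1}{n}}\big)\,dV\le C$.
\item If $u\in\cE^1(\Omega)$, then $\displaystyle\log\int_\Omega e^{-u}\,dV\le \frac{\bfI(u)}{(n+1)^{n+1}}+\log C$.
\item If $u\in\cF(\Omega)$ and $\mass(u)<1$, then $\displaystyle\int_\Omega e^{-nu}\,dV\le \frac{C}{1-\mass(u)}$.
\item If $K\subset\Omega$ is compact, then $\mathrm{Vol}(K)\le C\exp\big(-n\,\Capa(K,\Omega)^{-1/n}\big)$.
\end{enumerate}
\end{thm}

Radial functions on $\bB$ show that the exponents cannot be improved. Statements (2) and (3) are the sharp Moser--Trudinger and Brezis--Merle--Demailly inequalities conjectured by Berman and Berndtsson \cite{BB22}. They proved (2) with a factor $1+\delta$ in front of the energy and an additive constant that blows up as $\delta\to0$. They obtained the critical inequalities for $S^1$-invariant functions on the ball (see also \cite{BB14}). Uniform integrability under a mass bound goes back to Demailly \cite{Dem09} and to \AA hag, Cegrell, Ko\l odziej, Pham and Zeriahi \cite{ACKPZ}. The latter paper proves (4) with an extra factor that grows like a power of $\Capa(K,\Omega)^{-1}$. To our knowledge, none of (1)--(4) was known for $n\ge2$ without a symmetry assumption.

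On the ball we can also determine the best constants and all extremal functions.

\begin{thm}\label{thm-ball}
For $u\in\cE^1(\bB)$ set $Z(u)=\mathrm{Vol}(\bB)^{-1}\int_{\bB}e^{-u}\,dV$. Then
\begin{equation}\label{eq-ball}
\log Z(u)\le \frac{\bfI(u)}{(n+1)^{n+1}}+\sum_{k=1}^n\frac1k\Big(1-\frac1{Z(u)}\Big)^k .
\end{equation}
Equality holds if and only if $u=(n+1)\log(1-p+p|z|^2)$ for some $p\in[0,1)$. In particular, the supremum of $\log Z-(n+1)^{-(n+1)}\bfI$ is $1+\frac12+\dots+\frac1n$, and it is not attained.
\end{thm}

The one-variable analogue of \eqref{eq-ball} is due to Carleson and Chang \cite{CC86} and to Beckner \cite{Bec93}.

Theorem \ref{thm-Cn} is a special case of a result on singular spaces. Let $X$ be a quasi-regular Fano cone of dimension $n$, with vertex $o$, adapted measure $\mu$ and unit ball $\bB_X$ (see section \ref{sec-cone}). Its quotient by $\bC^*$ is a log Fano pair $(S,\Delta)$. Let $A$ be the log discrepancy and $d$ the volume of the valuation defined by the grading. Set
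\begin{equation}
\kappa=A\,d^{1/n},
\end{equation}
so that $\kappa^n$ is the normalized volume of this valuation.

\begin{thm}\label{thm-cone}
For a quasi-regular Fano cone $X$, the following are equivalent.
\begin{enumerate}[(1)]
\item $(S,\Delta)$ is K-semistable.
\item There is $C>0$ such that for every open set $\Omega\subset\bB_X$, every $u\in\cT(\Omega)$ and every $t>0$,
\begin{equation}\label{eq-main}
\mu(\{u\le -t\})\le C\exp\Big(-\kappa\int_0^t m_u(s)^{-1/n}\,ds\Big).
\end{equation}
\item There is $C>0$ such that for every open set $\Omega\subset\bB_X$ and every $u\in\cT(\Omega)$ with $\bfI(u)\le1$,
\begin{equation}\label{eq-moser}
\int_\Omega\exp\big(\kappa|u|^{\frac{n+1}{n}}\big)\,d\mu\le C .
\end{equation}
\end{enumerate}
Moreover, (3) never holds with $\kappa$ replaced by a larger number.
\end{thm}

\begin{rem}
\begin{enumerate}
\item For $X=\bC^n$ we have $\kappa=n$. If $\Omega=\bB$ and $u$ is radial and not constant near the origin, then \eqref{eq-main} is an equality with $C=\mathrm{Vol}(\bB)$. So \eqref{eq-main} is a form of Talenti's comparison theorem \cite{Tal76} for the complex Monge--Amp\`ere operator, up to a multiplicative constant.
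\item Guedj and Trusiani \cite{GT23} proved subcritical Moser--Trudinger inequalities near isolated klt singularities, and identified the expected threshold in terms of the normalized volume. Theorem \ref{thm-cone} gives the inequality at the threshold itself for K-semistable quasi-regular cones. The singularities need not be isolated.
\item We do not prove the critical inequality for irregular cones, or for klt singularities that are not K-semistable cones.
\end{enumerate}
\end{rem}

Here is an outline of the proof. In \cite{Li22}, a torus of automorphisms prevents the Ding energy from being coercive in the usual sense. When the Futaki invariant vanishes, however, rays and valuations can be twisted by the torus without changing their Ding invariant. The estimates are then carried out on a well chosen twist. A similar invariance holds for the dilations of $X$, which cause the loss of compactness at the critical exponent.

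Given a compact set $K$, we twist the ray $(V_K-s)^+$, where $V_K$ is the global extremal function of $K$. The twisted ray is bounded and has constant energy. Its limit comes from a metric on the base $S$, and the Ohsawa--Takegoshi theorem bounds $\mu(K)$ in terms of this limit. This step replaces symmetrization. On $S$ we use the lower bound for the Ding energy, which rests on the existence theorem of \cite{Li22}. Finally, an obstacle problem compares the energy of $V_K$ with the local Monge--Amp\`ere masses of $u$, with no loss in the constant.

Several other ingredients have earlier sources. The compactification of the cone and the exponent $\frac{n+1}{n}A$ appear in \cite{LL19}. Lemma \ref{lem-homog} is a version of Rumely's Robin formula \cite{Rum07,BB10}. The use of $L^2$ extension in a scaling family is in the spirit of \cite{BL16}. Lemma \ref{lem-obstacle} is a relative form of the subextension estimates of \cite{CKZ11}. The decomposition into shells follows Maz'ya's capacitary method \cite{Maz11}.

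\section{Preliminaries}

\subsection{Fano cones}\label{sec-cone}

Let $R=\bigoplus_{k\ge0}R_k$ be a finitely generated normal graded domain with $R_0=\bC$. Assume that the induced $\bC^*$-action $(\lambda,z)\mapsto\lambda\cdot z$ on $X=\mathrm{Spec}\,R$ is faithful. We call $X$ a \emph{quasi-regular Fano cone} if it has klt singularities.

We recall its structure (see \cite{Kol04,LX20}). On $S=\mathrm{Proj}\,R$ there is an ample $\bQ$-divisor $M=\sum_i\frac{p_i}{q_i}D_i$, with fractions in lowest terms, such that $R_k=H^0(S,\lfloor kM\rfloor)$. Set $\Delta=\sum_i(1-\frac1{q_i})D_i$. Then $(S,\Delta)$ is a log Fano pair, and
\[
-(K_S+\Delta)\sim_\bQ A\,M,\qquad d=(M^{n-1}).
\]
A homogeneous generator of a pluricanonical bundle of $X$ defines the adapted measure $\mu$. It is locally finite, it is a smooth flat volume form on $X^{\rm reg}$, and
\begin{equation}\label{eq-muscale}
\mu(\lambda\cdot K)=|\lambda|^{2A}\mu(K).
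\end{equation}

Fix a basis $(h_i)$ of $R_\ell$ with $\ell$ sufficiently divisible, and set
\[
\varrho=\frac1\ell\log\sum_i|h_i|^2,\qquad \bB_X=\{\varrho<0\}.
\]
A \emph{homogeneous potential} is a psh function $\rho=\varrho+O(1)$ on $X$ such that $\rho(\lambda\cdot z)=\rho(z)+\log|\lambda|^2$. Homogeneous potentials are the same as bounded psh metrics on $M$. Thus $A\rho$ is a metric on $-(K_S+\Delta)$, and it defines a measure $e^{-A\rho}$ on $S$. Integration along the orbits gives
\begin{equation}\label{eq-fubini}
\mu(\{\rho<0\})=c_X\int_S e^{-A\rho},
\end{equation}
where $c_X>0$ does not depend on $\rho$.

We need the Lichnerowicz bound of \cite{GMSY}, in the following algebraic form.

\begin{lem}\label{lem-lich}
If $(S,\Delta)$ is K-semistable, then $R_k=0$ for $0<k<A/n$.
\end{lem}
\begin{proof}
A nonzero element of $R_k$, with $k>0$, defines a nonzero effective divisor $D\sim_\bQ kM$. Its coefficient along a prime divisor $F$ lies in $q_F^{-1}\mathbb Z$, where $q_F$ is the denominator of the coefficient of $F$ in $M$. The log discrepancy of $F$ with respect to $(S,\Delta)$ is $q_F^{-1}$. Hence $\lct(S,\Delta;D)\le 1$, and the $\alpha$-invariant of $(S,\Delta)$ is at most $k/A$. A K-semistable pair of dimension $n-1$ has $\alpha\ge 1/n$ by \cite{FO18,BJ20}.
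\end{proof}

Let $\hvol(X,o)$ be the infimum of the normalized volumes of valuations centered at $o$. By definition $\hvol(X,o)\le\kappa^n$.

\begin{thm}[\cite{Liu18,LX20}]\label{thm-nvol}
We have $\hvol(X,o)=\inf_\fa\lct(\fa)^n\,\mult(\fa)$, where $\fa$ runs over the $\mathfrak m_o$-primary ideals. The equality $\hvol(X,o)=\kappa^n$ holds if and only if $(S,\Delta)$ is K-semistable.
\end{thm}

\subsection{Potentials of logarithmic growth}\label{sec-lelong}

Let $Y=\mathrm{Proj}\,R[t]$ with $\deg t=1$, and let $L=\mathcal O_Y(1)$. Then $Y$ is a normal compactification of $X$, and $L$ is an ample $\bQ$-line bundle with $(L^n)=d$. Put $\psi=\varrho^+$. The bounded psh metrics on $L$ correspond to the elements of
\[
\cL=\{\phi\text{ psh on }X:\ \phi-\psi\text{ is bounded}\}.
\]
Each $\phi\in\cL$ satisfies $\int_X\MA(\phi)=d$. We use the unnormalized Monge--Amp\`ere energy, which is determined by $\bfE(\psi)=0$ and
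\begin{equation}\label{eq-cocycle}
\bfE(\phi)-\bfE(\phi')=\frac1{n+1}\sum_{j=0}^n\int_X(\phi-\phi')\,(\ddc\phi)^j\wedge(\ddc\phi')^{n-j}.
\end{equation}
An \emph{obstacle} is a function $f$ on $X$ such that $f-\psi$ extends continuously to $Y$.

The following facts are standard. They follow by pulling back to a resolution of $Y$ and applying \cite{BT82,BB10,BEGZ}.
\begin{enumerate}[(P1)]
\item $\bfE$ is increasing and continuous along decreasing sequences. It satisfies $\bfE(\phi+c)=\bfE(\phi)+cd$ and $\bfE(\phi)-\bfE(\phi')\ge\int_X(\phi-\phi')\,\MA(\phi)$.
\item For an obstacle $f$, the envelope $P(f)=\sup\{\phi\in\cL:\phi\le f\}$ lies in $\cL$. The measure $\MA(P(f))$ is carried by $\{P(f)=f\}$.
\item Let $K\subset X$ be compact and nonpluripolar. Let $V_K$ be the upper semicontinuous regularization of $\sup\{\phi\in\cL:\phi\le0\text{ on }K\}$. Then $V_K\in\cL$ and $V_K\ge0$. Moreover $V_K=0$ on $K$ outside a pluripolar set, and $\MA(V_K)$ is carried by $\{V_K=0\}$.
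\item If $\phi\le f$ are locally bounded psh functions on an open set, then ${\bf 1}_{\{\phi=f\}}\MA(\phi)\le\MA(f)$ there.
\end{enumerate}

\subsection{The Ding energy and $L^2$ extension}

Let $(S,\Delta)$ be a log Fano pair of dimension $k$, and put $N=-(K_S+\Delta)$. For bounded psh metrics $\vphi,\vphi'$ on $N$ set
\begin{align*}
\overline\bfE_S(\vphi,\vphi')&=\frac{1}{(k+1)(N^k)}\sum_{j=0}^k\int_S(\vphi-\vphi')(\ddc\vphi)^j\wedge(\ddc\vphi')^{k-j},\\
\bfD_S(\vphi)&=-\log\int_Se^{-\vphi}-\overline\bfE_S(\vphi,\vphi_{\rm ref}),
\end{align*}
where $\vphi_{\rm ref}$ is a fixed reference metric.

\begin{thm}[\cite{Li22,LXZ22,BBEGZ}]\label{thm-KE}
A K-polystable log Fano pair admits a K\"ahler--Einstein metric. If such a metric exists, then the minimizers of $\bfD_S$ among finite energy metrics are exactly the K\"ahler--Einstein potentials, up to additive constants.
\end{thm}

\begin{prop}\label{prop-ding}
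If $(S,\Delta)$ is K-semistable, then $\bfD_S$ is bounded from below.
\end{prop}

For Fano manifolds this is proved in \cite{Li17}. In Appendix \ref{app} we deduce the general case from Theorem \ref{thm-KE} by the same strategy. The appendix is not needed for $X=\bC^n$, where $S=\bP^{n-1}$ is K\"ahler--Einstein.

We use the extension theorem of Ohsawa and Takegoshi in the following form. Here $d\lambda$ is Lebesgue measure on $\bD$.

\begin{thm}[\cite{OT87,GZ15}]\label{thm-OT}
Let $W$ be a Stein manifold and $W\to\bD$ a holomorphic submersion with fibres $W_t$. Let $\nu_t$ be the measures on the fibres defined by a locally bounded psh metric on $-K_{W/\bD}$, and assume $\nu_0(W_0)<\infty$. Then there is a holomorphic function $h$ on $W$ such that $h=1$ on $W_0$ and
\[
\int_\bD\Big(\int_{W_t}|h|^2\,d\nu_t\Big)d\lambda(t)\le C_{\rm OT}\,\nu_0(W_0),
\]
where $C_{\rm OT}$ is an absolute constant.
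\end{thm}

\section{Twists of potentials on a Fano cone}

\subsection{Twists and energy}

\begin{defn}
For $\phi\in\cL$ and $0<|t|\le1$, the \emph{twist} of $\phi$ by $t$ is
\[
\phi_t(z)=\phi(t^{-1}\cdot z)+\log|t|^2 .
\]
\end{defn}

The function $(z,t)\mapsto\phi_t(z)$ is psh, and it differs from $\max(\varrho(z),\log|t|^2)$ by a bounded amount. Since $X$ is normal, it extends to a psh function on $X\times\bD$. Its restriction to $t=0$ is a homogeneous potential, called the \emph{Robin function} of $\phi$.

\begin{lem}\label{lem-twist}
For $\phi\in\cL$ and $0<|t|\le1$ we have
\begin{align}
\bfE(\phi^+)&=\bfE(\phi)+\frac1{n+1}\int_X(-\phi)^+\,\MA(\phi),\label{eq-trunc}\\
\bfE(\phi_t)&=\bfE(\phi)+\frac{d}{n+1}\log|t|^2.\label{eq-twist}
\end{align}
\end{lem}
\begin{proof}
The difference $\phi^+-\phi$ vanishes outside the open set $\{\phi<0\}$, and on that set $\phi^+=0$. So in \eqref{eq-cocycle} only the term without a factor $\ddc\phi^+$ survives. This is \eqref{eq-trunc}.

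A change of variables in \eqref{eq-cocycle} gives $\bfE(\phi_t)-\bfE(\psi_t)=\bfE(\phi)$. Now $\psi_t=\max(\varrho,\log|t|^2)$, so $(\psi_t)^+=\psi$. The measure $\MA(\psi_t)$ has mass $d$ and is carried by $\{\varrho=\log|t|^2\}$. Applying \eqref{eq-trunc} to $\psi_t$ gives $\bfE(\psi_t)=\frac d{n+1}\log|t|^2$.
\end{proof}

From now on we set
\begin{equation}
\gamma=\frac{n+1}{n}A .
\end{equation}

\begin{rem}
By \eqref{eq-muscale} and \eqref{eq-twist}, this is the only exponent greater than $A$ for which
\[
-\log\int_Xe^{-\gamma\phi}\,d\mu-\frac\gamma d\,\bfE(\phi)
\]
is invariant under twisting. This invariance is the vanishing of the Futaki invariant that underlies the twisting in \cite{Li22}. The functional is the Ding energy of $Y$ with the divisor at infinity taken with coefficient $1-A/n$. That coefficient may be negative, so we pass to the base $S$ before using Theorem \ref{thm-KE}.
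\end{rem}

\begin{lem}\label{lem-homog}
For every homogeneous potential $\rho$ we have $\frac\gamma d\,\bfE(\rho^+)=\overline\bfE_S(A\rho,A\varrho)$.
\end{lem}
\begin{proof}
The claim is equivalent to
\begin{equation}\label{eq-rumely}
\bfE(\rho^+)=\frac1{n+1}\sum_{j=0}^{n-1}\int_S(\rho-\varrho)(\ddc\rho)^j\wedge(\ddc\varrho)^{n-1-j}.
\end{equation}
Both sides are continuous along decreasing sequences. By the regularization theorem of \cite{CGZ13} we may assume that $\rho$ is a smooth metric on $M$.

If $c>0$ and $\log|t|^2=-c$, then $(\rho+c)^+=(\rho^+)_t+c$. By \eqref{eq-twist}, replacing $\rho$ by $\rho+c$ adds $\frac n{n+1}cd$ to both sides of \eqref{eq-rumely}. So we may assume that $\rho>\varrho$ away from $o$.

Apply \eqref{eq-cocycle} to $\rho^+$ and $\psi$. The measure $\MA(\rho^+)$ is carried by $\{\rho=0\}$, where $\rho^+=\psi=0$. Hence the term $j=n$ vanishes. For $j<n$, consider $(\ddc\rho^+)^j\wedge(\ddc\psi)^{n-j}$. It vanishes on $\{\varrho<0\}$, where $\psi=0$. It vanishes on $\{\varrho>0\}$, where all factors are pulled back from $S$. Near $\{\varrho=0\}$ we have $\rho^+=\rho$, and on this set $\rho^+-\psi=\rho-\varrho$.

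It remains to push this measure forward to $S$. We work over the Zariski open set where $S$ is smooth and the action is free, since its complement carries no mass. Approximate $\psi$ by $\chi(\varrho)$, with $\chi$ smooth and convex and $\chi'$ increasing from $0$ to $1$. With $k=n-j$ we have
\[
(\ddc\rho)^j\wedge(\ddc\chi(\varrho))^{k}=(\chi'^k)'(\varrho)\,d\varrho\wedge d^c\varrho\wedge(\ddc\rho)^j\wedge(\ddc\varrho)^{k-1}.
\]
Integration along the orbits gives $(\ddc\rho)^j\wedge(\ddc\varrho)^{n-1-j}$. This proves \eqref{eq-rumely}.
\end{proof}

\subsection{Twists of extremal functions}

\begin{prop}\label{prop-robin}
Assume that $R_k=0$ for $0<k<A/n$. Let $K\subset X$ be compact with $\mu(K)>0$, and let $\rho$ be the Robin function of $V_K$. Then
\begin{equation}\label{eq-robin}
\bfE(\rho^+)\ge\bfE(V_K)\qquad\text{and}\qquad \mu(K)\le C_0\,\mu(\{\rho<0\}),
\end{equation}
where $C_0=(n+1)(A+1)C_{\rm OT}/\pi$.
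\end{prop}
\begin{proof}
Set $\Phi(z,t)=\max((V_K)_t(z),0)$. This is a psh function on $X\times\bD$. The difference $\Phi(z,t)-\psi(z)$ is bounded, and $\Phi(\cdot,0)=\rho^+$.

We first compare energies. For $t\ne0$, property (P3) shows that $\MA((V_K)_t)$ is carried by the set where $(V_K)_t=\log|t|^2$. So the correction terms in \eqref{eq-trunc} and \eqref{eq-twist} cancel:
\[
\bfE(\Phi(\cdot,t))=\bfE(V_K)\qquad(0<|t|<1).
\]
Let $\phi^\epsilon\in\cL$ be the upper semicontinuous regularization of $\sup_{0<|t|\le\epsilon}\Phi(\cdot,t)$. Then $\bfE(\phi^\epsilon)\ge\bfE(V_K)$. As $\epsilon\downarrow0$, the functions $\phi^\epsilon$ decrease to an element of $\cL$. This limit is at most $\rho^+$, because $\Phi$ is upper semicontinuous. The first inequality now follows from (P1).

For the second inequality, choose a nonzero $g\in R$ that vanishes on $X^{\rm sing}$. Apply Theorem \ref{thm-OT} to $W=\{g\ne0\}\times\bD$ and $\nu_t=e^{-\gamma\Phi(\cdot,t)}\mu$. By \eqref{eq-muscale},
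\[
\nu_0(W_0)=\Big(1+\frac{A}{\gamma-A}\Big)\mu(\{\rho<0\})=(n+1)\,\mu(\{\rho<0\}).
\]
We obtain a holomorphic function $h$ with $h(\cdot,0)=1$ and
\begin{equation}\label{eq-OTcone}
\int_\bD\int_X|h|^2e^{-\gamma\Phi}\,d\mu\,d\lambda\le (n+1)\,C_{\rm OT}\,\mu(\{\rho<0\}).
\end{equation}
Being locally square integrable, $h$ extends to $X^{\rm reg}\times\bD$. By normality it extends to $X\times\bD$.

We claim that $h$ depends only on $t$. For almost every $t$, the function $h(\cdot,t)$ is square integrable against $e^{-\gamma\psi}\mu$. This measure is $S^1$-invariant, so each Fourier component $h_k\in R_k$ of $h(\cdot,t)$ is square integrable too. For $a\ge0$, homogeneity gives
\[
\int_{\{a\le\varrho<a+1\}}|h_k|^2e^{-\gamma\psi}\,d\mu=e^{(k+A-\gamma)a}\int_{\{0\le\varrho<1\}}|h_k|^2e^{-\gamma\psi}\,d\mu .
\]
Hence $h_k=0$ for $k\ge\gamma-A=A/n$. By hypothesis $h_k=0$ for $0<k<A/n$ as well. This proves the claim.

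Finally, $\Phi(\cdot,t)=0$ almost everywhere on $t\cdot K$ by (P3). So the left side of \eqref{eq-OTcone} is at least
\[
\mu(K)\int_\bD|h(t)|^2|t|^{2A}\,d\lambda\ \ge\ \frac{\pi}{A+1}\,\mu(K),
\]
where we used $h(0)=1$ and the sub-mean value inequality on circles.
\end{proof}

\section{Proof of Theorem \ref{thm-cone}}

Steps 1 and 2 hold on every quasi-regular Fano cone. Step 3 proves (1)$\Rightarrow$(2), Step 4 proves (2)$\Rightarrow$(3), and Step 5 proves the remaining assertions.

\subsection{Step 1: Lowering an obstacle}

\begin{lem}\label{lem-obstacle}
Let $U\Subset X$ be open. Let $f_1\le f_0$ be obstacles that agree outside $U$ and are both psh on $U$. Then
\begin{equation}\label{eq-obstacle}
\bfE(P(f_1))-\bfE(P(f_0))\ge\frac1{n+1}\sum_{j=0}^n\int_U(f_1-f_0)\,(\ddc f_1)^j\wedge(\ddc f_0)^{n-j}.
\end{equation}
\end{lem}
\begin{proof}
Each integral on the right is nonpositive, and we may assume that all of them are finite. Put $f_s=(1-s)f_0+sf_1$. Fix $N\ge1$ and let $\phi^k=P(f_{k/N})$ for $0\le k\le N$.

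By (P2), $\MA(\phi^k)$ is carried by $\{\phi^k=f_{k/N}\}$. Since $\phi^{k-1}\le f_{(k-1)/N}$, we have $\phi^k-\phi^{k-1}\ge (f_1-f_0)/N$ on this set. Then (P1) gives
\[
\bfE(\phi^k)-\bfE(\phi^{k-1})\ge\frac1N\int_U(f_1-f_0)\,\MA(\phi^k)\ge\frac1N\int_U(f_1-f_0)\,\MA(f_{k/N}).
\]
The last inequality uses $f_1-f_0\le0$ and the bound $\MA(\phi^k)\le\MA(f_{k/N})$ on $U$, which follows from (P2) and (P4).

Sum over $k$ and let $N\to\infty$. The function $s\mapsto\int_U(f_1-f_0)\MA(f_s)$ is a polynomial, so the Riemann sums converge to its integral over $[0,1]$. That integral is the right side of \eqref{eq-obstacle}.
\end{proof}

\subsection{Step 2: The energy of a sublevel set}

\begin{prop}\label{prop-shell}
Let $\Omega\subset\bB_X$ be open, $u\in\cT(\Omega)$ and $t>0$. If $K=\{u\le-t\}$ satisfies $\mu(K)>0$, then
\begin{equation}\label{eq-shell}
\bfE(V_K)\ge\frac n{n+1}\,d^{1+\frac1n}\int_0^tm_u(s)^{-1/n}\,ds .
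\end{equation}
\end{prop}
\begin{proof}
Fix $N\ge2$ and put $\delta=t/N$. For $1\le i\le N-1$ set
\[
U_i=\{u<-i\delta\}\Subset\Omega,\qquad m_i=m_u(i\delta)<\infty .
\]
Define $w_i=\max(u+i\delta,-\delta)$ on $U_i$ and $w_i=0$ on $X\setminus U_i$. This function is continuous on $X$ and psh on $U_i$. It agrees with $u+i\delta$ outside a compact subset of $U_i$. By Stokes' theorem, $\int_{U_i}\MA(w_i)=m_i$.

Choose numbers $a_i\ge0$, and define obstacles by
\[
f^{(1)}=\psi,\qquad f^{(i+1)}=f^{(i)}+a_iw_i .
\]
We have $\psi=0$ on $\Omega$, and $w_j=-\delta$ on $U_i$ for $j<i$. So $f^{(i)}$ is constant on $U_i$. Apply Lemma \ref{lem-obstacle} on $U_i$. Only the term $j=n$ survives, and we get
\[
\bfE(P(f^{(i+1)}))-\bfE(P(f^{(i)}))\ge\frac{a_i^{n+1}}{n+1}\int_{U_i}w_i\,\MA(w_i)\ge-\frac{a_i^{n+1}\,\delta\, m_i}{n+1}.
\]

On $K$ the obstacle $f^{(N)}$ equals $-b$, where $b=\delta\sum_ia_i$. Hence $V_K\ge P(f^{(N)})+b$. Since $\bfE(P(\psi))=0$, we obtain
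\[
\bfE(V_K)\ge\delta\sum_{i=1}^{N-1}\Big(a_id-\frac{a_i^{n+1}m_i}{n+1}\Big).
\]
The left side is finite and the $a_i$ are arbitrary, so every $m_i$ is positive. Take $a_i=(d/m_i)^{1/n}$. As $m_u$ is nonincreasing,
\[
\bfE(V_K)\ge\frac n{n+1}\,d^{1+\frac1n}\,\delta\sum_{i=1}^{N-1}m_i^{-1/n}\ge\frac n{n+1}\,d^{1+\frac1n}\int_0^{t-\delta}m_u(s)^{-1/n}\,ds .
\]
Now let $N\to\infty$.
\end{proof}

\subsection{Step 3: The distribution estimate}

Assume that $(S,\Delta)$ is K-semistable. Let $K=\{u\le-t\}$. We may assume that $\mu(K)>0$. By Lemma \ref{lem-lich}, Proposition \ref{prop-robin} applies. Let $\rho$ be the Robin function of $V_K$. With constants that depend only on $X$, $\varrho$ and $\mu$, we have
\begin{align*}
\log\mu(K)&\le C_1+\log\int_Se^{-A\rho}&&(\text{by \eqref{eq-robin} and \eqref{eq-fubini}})\\
&\le C_2-\overline\bfE_S(A\rho,A\varrho)&&(\text{by Proposition \ref{prop-ding}})\\
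&= C_2-\frac\gamma d\,\bfE(\rho^+)&&(\text{by Lemma \ref{lem-homog}})\\
&\le C_2-\frac\gamma d\,\bfE(V_K)&&(\text{by \eqref{eq-robin}})\\
&\le C_2-A\,d^{1/n}\int_0^tm_u(s)^{-1/n}\,ds&&(\text{by \eqref{eq-shell}}).
\end{align*}
This is \eqref{eq-main}.

\subsection{Step 4: Reduction to one variable}

Assume (2), and enlarge $C$ so that $C\ge\mu(\bB_X)$. Let $u\in\cT(\Omega)$ be nonzero, and put $T=\max(-u)$. For $0<s<T$ the mass $m_u(s)$ is finite. It is also positive. Otherwise \eqref{eq-main} would give measure zero to the nonempty open set $\{u<-t\}$ for $s<t<T$.

Thus $\sigma(t)=\int_0^tm_u(s)^{-1/n}\,ds$ is a convex increasing homeomorphism from $[0,T)$ onto an interval $[0,\ell)$, with $\ell\le\infty$. Let $w$ be its inverse, extended by the constant $T$ on $[\ell,\infty)$. Then $w$ is absolutely continuous, $w(0)=0$, and $w'=m_u(w)^{1/n}$ almost everywhere on $(0,\ell)$. Therefore
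\begin{equation}\label{eq-w}
\int_0^\infty w'(x)^{n+1}\,dx=\int_0^Tm_u(t)\,dt=\bfI(u).
\end{equation}
For $0\le t<T$, the set $\{w>t\}$ has measure $e^{-\kappa\sigma(t)}$ with respect to $\kappa e^{-\kappa x}dx$. By \eqref{eq-main} and the layer cake formula,
\begin{equation}\label{eq-rearr}
\int_\Omega G(-u)\,d\mu\le C\int_0^\infty G(w(x))\,\kappa e^{-\kappa x}\,dx
\end{equation}
for every continuous nondecreasing function $G\ge0$.

Moser's lemma \cite{Mos71} provides a constant $c_n$ with the following property. If $y$ is absolutely continuous on $[0,\infty)$, with $y(0)=0$, $y'\ge0$ and $\int_0^\infty y'^{\,n+1}\le1$, then
\[
\int_0^\infty\exp\big(y(x)^{\frac{n+1}n}-x\big)\,dx\le c_n .
\]
Suppose $\bfI(u)\le1$. By \eqref{eq-w}, the lemma applies to $y(x)=\kappa^{\frac n{n+1}}w(x/\kappa)$. Taking $G(a)=\exp(\kappa a^{\frac{n+1}n})$ in \eqref{eq-rearr} proves (3).

\subsection{Step 5: Completion of the proof}

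Suppose that (3) holds with an exponent $\kappa'>0$ in place of $\kappa$. We show that $\kappa'^n\le\hvol(X,o)$.

Let $\fa$ be an $\mathfrak m_o$-primary ideal. Choose $g=(g_1,\dots,g_n)$ generating a reduction of $\fa$ at $o$. A reduction has the same multiplicity and the same log canonical threshold as $\fa$. After multiplying $g$ by a large constant, we can find a neighbourhood $\Omega\Subset\bB_X$ of $o$ such that $g:\Omega\to\bB$ is proper of degree $\mult(\fa)$, and $g$ is holomorphic near $\overline\Omega$.

For $t>0$, the function $u=\max(\log|g|^2,-t)$ lies in $\cT(\Omega)$ and satisfies $\bfI(u)=t\,\mult(\fa)$. Applying (3) to $\bfI(u)^{-1/(n+1)}u$ gives
\[
\mu\big(\Omega\cap\{|g|^2\le e^{-t}\}\big)\le C\exp\big(-\kappa'\,\mult(\fa)^{-1/n}\,t\big).
\]
So $|g|^{-2c}$ is $\mu$-integrable near $o$ for every $c<\kappa'\,\mult(\fa)^{-1/n}$. This means that $\lct(\fa)^n\mult(\fa)\ge\kappa'^n$. By Theorem \ref{thm-nvol},
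\[
\kappa'^n\le\hvol(X,o)\le\kappa^n .
\]
Thus $\kappa'\le\kappa$. If $\kappa'=\kappa$, then $\hvol(X,o)=\kappa^n$, and $(S,\Delta)$ is K-semistable by Theorem \ref{thm-nvol}. \qed

\section{Proof of Theorem \ref{thm-Cn} and Theorem \ref{thm-ball}}

We use two facts from \cite{Ceg98,Ceg04}. First, every $u$ in $\cE^1(\Omega)$, respectively $\cF(\Omega)$, is a decreasing limit of functions $u_j\in\cE_0(\Omega)\cap\cT(\Omega)$. Their energies, respectively masses, increase to that of $u$. Second, integration by parts is valid in $\cE_0(\Omega)$. In particular, for $u,v\in\cE_0(\Omega)$,
\begin{equation}\label{eq-parts}
\sum_{j=0}^n\int_\Omega(u-v)(\ddc u)^j\wedge(\ddc v)^{n-j}=\bfI(v)-\bfI(u).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-Cn}]
Energy, mass and capacity are invariant under translations and dilations, so we may assume that $\Omega\subset\bB$. By monotone convergence we may assume that $u\in\cT(\Omega)$. Apply Theorem \ref{thm-cone} to $X=\bC^n$ with $\varrho=\log|z|^2$. Here $S=\bP^{n-1}$, $A=n$, $d=1$ and $\kappa=n$. This gives (1).

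For $a\ge0$ and $I>0$, Young's inequality gives
\[
a\le n\,I^{-1/n}a^{\frac{n+1}n}+\frac{I}{(n+1)^{n+1}} .
\]
Take $a=|u|$ and $I=\bfI(u)$, and apply (1) to $I^{-1/(n+1)}u$. This gives (2).

For (3), put $\theta=\mass(u)<1$. In Step 4 we have $w(x)\le\theta^{1/n}x$. So \eqref{eq-rearr} gives
\[
\int_\Omega e^{-nu}\,dV\le\frac{C}{1-\theta^{1/n}}\le\frac{nC}{1-\theta}.
\]

For (4), let $K_\epsilon\Subset\Omega$ be the closed $\epsilon$-neighbourhood of $K$. Its relative extremal function lies in $\cT(\Omega)$, equals $-1$ on $K_\epsilon$, and has mass $\Capa(K_\epsilon,\Omega)$. Apply \eqref{eq-main} to this function with $t=1$. Then let $\epsilon\to0$, using $\Capa(K_\epsilon,\Omega)\to\Capa(K,\Omega)$ (see \cite{BT82}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ball}]
For $0<p<1$ let $\vphi_p=(n+1)\log(1-p+p|z|^2)$. This is a K\"ahler--Einstein potential on $\bP^n$, and it vanishes on $\partial\bB$. Put $q=p|z|^2/(1-p+p|z|^2)$. Then $\vphi_p=(n+1)\log\frac{1-p}{1-q}$. The Monge--Amp\`ere mass of $\vphi_p$ on the ball of radius $|z|$ is $(n+1)^nq^n$, and $\MA(\vphi_p)$ is a constant multiple of $e^{-\vphi_p}dV$. Direct integration gives
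\[
Z(\vphi_p)=\frac1{1-p},\qquad \frac{\bfI(\vphi_p|_\bB)}{(n+1)^{n+1}}=\int_0^p\frac{q^n\,dq}{1-q}=\log\frac1{1-p}-\sum_{k=1}^n\frac{p^k}k .
\]
Let $u\in\cE^1(\bB)$ be nonzero. Then $1<Z(u)<\infty$, so there is a unique $p\in(0,1)$ with $Z(\vphi_p)=Z(u)$. We must show that $\bfI(u)\ge\bfI(\vphi_p|_\bB)$, with equality only if $u=\vphi_p$.

We use section \ref{sec-lelong} and Lemma \ref{lem-obstacle} with $Y=\bP^n$, and with $L$ replaced by $(n+1)L=-K_{\bP^n}$. Choose $u_j\in\cE_0(\bB)\cap\cT(\bB)$ decreasing to $u$, and set $v_j=\max(u_j,\vphi_p)$ on $\bB$. Let $f$, $f_j$ and $g_j$ be the extensions of $u$, $u_j$ and $v_j$ by $\vphi_p$ outside $\bB$. Then $g_j$ is psh on $\bC^n$, and $f_j\le g_j$ are obstacles. By \eqref{eq-cocycle}, Lemma \ref{lem-obstacle} and \eqref{eq-parts},
\[
\bfE(g_j)-\bfE(\vphi_p)=\frac{\bfI(\vphi_p|_\bB)-\bfI(v_j)}{n+1},\qquad
\bfE(P(f_j))-\bfE(g_j)\ge\frac{\bfI(v_j)-\bfI(u_j)}{n+1}.
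\]
Hence $P(f_j)$ decreases to a finite energy potential $\phi\le f$ with
\begin{equation}\label{eq-ball1}
\bfE(\phi)-\bfE(\vphi_p)\ge\frac{\bfI(\vphi_p|_\bB)-\bfI(u)}{n+1}.
\end{equation}
On the other hand, the choice of $p$ gives
\begin{equation}\label{eq-ball2}
\int_{\bC^n}e^{-\phi}\,dV\ge\int_{\bC^n}e^{-f}\,dV=\int_{\bC^n}e^{-\vphi_p}\,dV .
\end{equation}
Since $\vphi_p$ minimizes the Ding energy, \eqref{eq-ball2} forces $\bfE(\phi)\le\bfE(\vphi_p)$. By \eqref{eq-ball1} we get $\bfI(u)\ge\bfI(\vphi_p|_\bB)$.

Suppose that equality holds. Then $\bfE(\phi)=\bfE(\vphi_p)$, so equality holds in \eqref{eq-ball2} and $\phi$ minimizes the Ding energy. Therefore $\phi=f$ almost everywhere, and $\phi$ is a K\"ahler--Einstein potential on $\bP^n$. Such a potential is real analytic on $\bC^n$. As $\phi=\vphi_p$ outside $\overline\bB$, we conclude that $\phi=\vphi_p$, and so $u=\vphi_p$. The last assertion of the theorem follows from \eqref{eq-ball} by letting $p\to1$.
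\end{proof}

\appendix

\section{The Ding energy of a K-semistable pair}\label{app}

\begin{proof}[Proof of Proposition \ref{prop-ding}]
By \cite{LWX21} there is a special test configuration $(\cS,\cD)\to\bC$ for $(S,\Delta)$ whose central fibre $(S_0,\Delta_0)$ is K-polystable. In particular its Futaki invariant is zero. By Theorem \ref{thm-KE}, the Ding energy $\bfD_{S_0}$ is bounded from below.

Put $\cN=-(K_{\cS/\bC}+\cD)$. Embed $\cS$ in $\bP^r\times\bC$ by a multiple of $\cN$, and let $\Psi$ be the induced Fubini--Study metric on $\cN$. We take $\Psi|_{S_0}$ as the reference metric on $S_0$. For $t\ne0$ we identify the fibre $S_t$ with $S$ by the $\bC^*$-action. Restrictions to fibres are denoted by subscripts.

By \cite{CGZ13} it suffices to bound $\bfD_S(\vphi)$ for smooth psh metrics $\vphi$. By \cite{Ber16}, the geodesic ray issuing from $\vphi$ is an $S^1$-invariant bounded psh metric $\Phi$ on $\cN$ over $\overline\bD$, with $\Phi_1=\vphi$. Consider the following functions of $s=-\log|t|^2$. The energy $\overline\bfE_S(\Phi_t,\vphi_{\rm ref})$ is affine, and $-\log\int_{S_t}e^{-\Phi_t}$ is convex \cite{Ber16,BBEGZ}. Their slopes at infinity are the invariants $\bfE^{\rm NA}$ and $\mathbf L^{\rm NA}$ of the test configuration (see \cite{Ber16} and \cite[Section 2]{Li22}). Both are zero, because the test configuration is special and has Futaki invariant zero. Hence, for $0<|t|\le1$,
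\begin{equation}\label{eq-ray}
\overline\bfE_S(\Phi_t,\vphi_{\rm ref})=\overline\bfE_S(\vphi,\vphi_{\rm ref}),\qquad \int_Se^{-\vphi}\le\int_{S_t}e^{-\Phi_t}.
\end{equation}
We compare each term of $\bfD_S(\vphi)$ with the corresponding term of $\bfD_{S_0}(\Phi_0)$.

\vskip 1mm
\noindent\emph{The energy.} The metric $\Psi$ differs by a bounded amount from the ray issuing from one fixed metric. So \eqref{eq-ray} gives $\overline\bfE_S(\Psi_t,\vphi_{\rm ref})\le C_1$, with $C_1$ independent of $t$ and $\vphi$. By the cocycle property,
\[
\overline\bfE_S(\vphi,\vphi_{\rm ref})\le C_1+\overline\bfE_{S_t}(\Phi_t,\Psi_t).
\]
By \cite{CGZ13} there are smooth psh metrics $\chi^k$ on $\cN$, pulled back from $\bP^r$, whose restrictions to $S_0$ decrease to $\Phi_0$. Fix $k$ and $\epsilon>0$. Upper semicontinuity gives $\Phi_t\le\chi^k_t+\epsilon$ for small $t$. The quantity $\overline\bfE_{S_t}(\chi^k_t,\Psi_t)$ is the integral of a fixed smooth form over the cycle $S_t$, so it is continuous at $t=0$. Let $t\to0$, then $\epsilon\to0$ and $k\to\infty$. We obtain
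\begin{equation}\label{eq-app1}
\overline\bfE_S(\vphi,\vphi_{\rm ref})\le C_1+\overline\bfE_{S_0}(\Phi_0,\Psi_0).
\end{equation}

\vskip 1mm
\noindent\emph{The integral.} Choose a relatively ample hypersurface $H\subset\cS$ that contains $\cS^{\rm sing}$, $S_0^{\rm sing}$ and the support of $\cD$, but does not contain $S_0$. The part of $\cS\setminus H$ over $\bD$ is a Stein manifold that submerses to $\bD$. Apply Theorem \ref{thm-OT} to it, with $\nu_t=e^{-\Phi_t}$.

Since $\Phi$ is bounded and $\cD$ is effective, the resulting function $h$ is locally square integrable on $\cS^{\rm reg}$. It therefore extends across $H$, and then to all of $\cS$ over $\bD$ by normality. The fibres are compact and connected, so $h=h(t)$ with $h(0)=1$. Together with \eqref{eq-ray} this gives
\begin{equation}\label{eq-app2}
\pi\int_Se^{-\vphi}\le\int_\bD|h(t)|^2\Big(\int_{S_t}e^{-\Phi_t}\Big)d\lambda\le C_{\rm OT}\int_{S_0}e^{-\Phi_0}.
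\end{equation}

By \eqref{eq-app1} and \eqref{eq-app2}, we have $\bfD_S(\vphi)\ge\bfD_{S_0}(\Phi_0)-C_1-\log(C_{\rm OT}/\pi)$. The right side is bounded from below independently of $\vphi$.
\end{proof}

\end{document}
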